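# Fourier's law for a chain of rotors with conservative noise between two heat baths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady state of a chain of $N$ rotors with an arbitrary smooth nearest-neighbour potential. The chain is coupled at its ends to two Langevin baths and is perturbed by an energy-conserving noise that acts only on the momenta. A Chapman–Enskog procedure, in which the temperature is not expanded, decomposes the energy current at all temperatures at once. From this decomposition we obtain Fourier's law: $N$ times the stationary current converges to $\int_{T_R}^{T_L}\kappa(T)\,dT$, where $\kappa$ is the Green–Kubo conductivity. The temperature profile converges uniformly to the solution of the stationary nonlinear heat equation, and local equilibrium holds at every interior point. The coupling, the positive noise strength and the bath temperatures are arbitrary.

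## 1. Introduction

Fourier's law predicts that a chain of length $N$, kept between baths at temperatures $T_L$ and $T_R$, carries a current of order $1/N$. The constant should be determined by an equilibrium quantity, the Green–Kubo conductivity. Deriving this from a mechanical model is a central open problem of statistical mechanics [6]. The law fails for harmonic chains [26]. Simulations support it for the chain of rotors [14, 15], where even the existence of a steady state for three rotors needs a delicate argument [10].

A standard intermediate problem is obtained by adding a noise that conserves the energy. Fourier's law is known for purely stochastic exchange models [19]. For harmonic chains it is known with self-consistent reservoirs [4] and, by the work of Bernardin and Olla [1], with a noise that rotates neighbouring momenta. These proofs use exact identities for the current, which are lost when the forces are nonlinear.

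For nonlinear chains the available results are of another kind:

- existence of steady states and convergence of the Green–Kubo integral [2, 5];
- weak-coupling limits and expansions [3, 21];
- equilibrium fluctuations, for a nearly harmonic potential and a noise that also acts on the positions [25].

The recent paper [20] describes the two remaining obstacles. The current is not a gradient, and entropy does not control large energies.

We consider rotors with the noise of [1], and we prove that
$$
\lim_{N\to\infty}NJ_N=\int_{T_R}^{T_L}\kappa(T)\,dT ,
$$
together with convergence of the temperature profile and local equilibrium (Theorem 9.1). To our knowledge this is the first proof of the stationary Fourier law for a nonlinear Hamiltonian chain with an energy-conserving noise. The noise carries part of the heat, and we show that the forces make a strictly positive contribution to $\kappa$. We do not treat the deterministic chain or unbounded forces, and we obtain no rate of convergence.

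The strategy resembles the analysis of the high-field Wigner–BGK equation by Manzini and Frosali [22], which builds on the modified Chapman–Enskog method of [23]. They keep the force together with the collisions in the leading operator. They leave the projection on its kernel unexpanded, and they find the transport coefficients by inverting the operator on the complement. Here the Knudsen number is $\epsilon=1/N$, the leading operator is the full generator, and the kernel is parametrized by the temperature.

In infinitely many variables the inversion can only be approximate. It then becomes a fluctuation–dissipation decomposition in the sense of Varadhan [27], a tool applied to the steady state of a lattice gas in [18]. The usual proof needs a spectral gap for the noise on the energy shells and a sector condition. Neither is available, since our noise does not move the positions. We replace them by a cell problem, which is a microcanonical version of the hypocoercive estimate of [11], and by a Liouville theorem. The latter combines sublinear growth with a Caccioppoli inequality, as in homogenization [16, 24].

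Sections 2 and 3 present the model and the first bounds. Section 4 treats the leading-order problem. The current is expanded in Section 5, and the conductivity is identified in Section 6. Section 7 controls large energies, and Section 8 proves uniqueness for the limit problem. The main theorem is proved in Section 9.

## 2. Rotor chains with conservative noise

Let $\mathbb S=\mathbb R/2\pi\mathbb Z$. Rotor $x$ has angle $q_x\in\mathbb S$ and momentum $p_x\in\mathbb R$, and we put $r_x=q_x-q_{x-1}$. We fix $\gamma>0$ and $V\in C^\infty(\mathbb S)$. Adding a constant, we take $V\ge0$. The usual choice is $V=1-\cos r$.

With $D_x=\partial_{r_x}-\partial_{r_{x+1}}$, which is the derivative in $q_x$, set
$$
A_x=p_xD_x+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x},\qquad X_x=p_{x+1}\partial_{p_x}-p_x\partial_{p_{x+1}} .
$$
The generator of the infinite chain is
$$
L=A+\gamma S,\qquad A=\sum_xA_x,\qquad S=\sum_xX_x^2 .
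$$
The energies $e_x=p_x^2/2+V(r_x)$ satisfy $Le_x=j_{x-1}-j_x$, where
$$
j_x=j^a_x+\gamma(p_x^2-p_{x+1}^2),\qquad j^a_x=-p_xV'(r_{x+1})=X_x\big(p_{x+1}V'(r_{x+1})\big).\tag{2.1}
$$

The Gibbs measure $\mu_T$ is the product measure with one-site density proportional to $e^{-e_x/T}$. We write $\hat f(T)=\mu_T(f)$, and $\|\cdot\|_T$ for the norm of $L^2(\mu_T)$. The mean energy $\hat e(T)$ is positive, strictly increasing, and equal to $T/2+O(1)$. Shifts are denoted by $\tau_x$, with $\tau=\tau_1$.

A function is *local* if it depends on finitely many $r_x,p_x$. In bounds for a local function, $|p|$ is the norm of a fixed finite set of momenta. We use four classes of local functions.

- $\mathcal S$: smooth, with all derivatives of polynomial growth.
- $\mathcal G$: smooth, and $O(1+|p|)$ together with all derivatives.
- $\mathcal D$: smooth, and bounded together with all derivatives.
- $\mathcal B$: continuous and $O(1+|p|^2)$.

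Thus $L\mathcal D\subset\mathcal B$ and $X_x\mathcal G\subset\mathcal B$.

For a finite set $\Lambda$, let $P_\Lambda$ be the average over the rotations of $(p_x)_{x\in\Lambda}$. Wirtinger's inequality gives, in $L^2$ of any rotation-invariant measure,
$$
\|f-P_{\{x,x+1\}}f\|\le\|X_xf\|,\qquad \|f\circ O-f\|\le2\|X_xf\|\tag{2.2}
$$
for every orthogonal map $O$ of the plane $(p_x,p_{x+1})$. We denote by $s_x$ the exchange of $p_x$ and $p_{x+1}$. The map $C_{x,y}=s_{y-1}\circ\dots\circ s_x$ carries $p_x$ to the site $y$.

**Lemma 2.1.** *Let $\Lambda$ be an interval with at least two sites, and let $f\in\mathcal S$ satisfy $P_\Lambda f=0$. Then $f=\sum_{x,x+1\in\Lambda}X_xg_x$, where each $g_x$ is an integral of rotated copies of $f$ against a finite signed measure that does not depend on $f$. If $\Lambda=\{x,x+1\}$, we can take $|g_x|\le\int_0^{2\pi}|f\circ e^{\theta X_x}|\,d\theta$.*

**Proof.** Every rotation $O$ is a product of a fixed number of rotations in adjacent coordinate planes, with angles measurable in $O$. Telescope $f-f\circ O$ along this product, using
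$$
f\circ e^{\theta X}-f=X\int_0^\theta f\circ e^{\theta' X}d\theta',
$$
and average over $O$. ∎

The lemma applies in particular to every function that is odd in one momentum.

## 3. The stationary problem

The finite chain has variables $p_1,\dots,p_N$ and $r_2,\dots,r_N$. Its generator $L_N$ is obtained from $L$ by deleting the terms that contain other variables and adding
$$
T_L\partial_{p_1}^2-p_1\partial_{p_1}+T_R\partial_{p_N}^2-p_N\partial_{p_N},\qquad T_L,T_R>0 .
$$
Here $e_1=p_1^2/2$. When we shift a configuration, we first extend it by zeros. For a stationary law $\nu=\nu_N$ we put
$$
k_x=p_x^2,\qquad \bar k=\frac1N\sum_xk_x,\qquad T_x=\nu(k_x).
$$
The results below hold for any choice of stationary laws. Constants $C$ never depend on $N$.

**Lemma 3.1.** *A stationary law exists. Every stationary law has all polynomial moments and a smooth density $\rho$. The current*
$$
J=J_N:=T_L-T_1=T_N-T_R=\nu(j_x),\qquad 1\le x<N,
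$$
*and the quantities $\mathcal I_x=\nu((X_x\log\rho)^2)$, $\mathcal I=\sum_x\mathcal I_x$, satisfy*
$$
\gamma\mathcal I+T_L\,\nu\Big(\big(\partial_{p_1}\log\rho+\tfrac{p_1}{T_L}\big)^2\Big)+T_R\,\nu\Big(\big(\partial_{p_N}\log\rho+\tfrac{p_N}{T_R}\big)^2\Big)=\Big(\frac1{T_R}-\frac1{T_L}\Big)J.\tag{3.1}
$$

**Proof.** Let $\Phi=1+\sum_x(1+\sigma x(N+1-x))e_x$. The weights are strictly concave and $j^a$ is linear in $p$. For small $\sigma$ this gives $L_N\Phi\le-\gamma\sigma|p|^2+C_N$. The carré du champ of $\Phi$ is at most $C_N(\sigma^2|p|^4+|p|^2)$. Hence, for each integer $i$ and $\sigma$ small, $L_N\Phi^i\le-c\Phi^i+c'$ with $c,c'>0$ depending on $N$ and $i$. This gives existence and the moments.

The brackets of $\partial_{p_1}$ with the $X_x$ produce every $\partial_{p_x}$, and their brackets with $A$ produce every $D_x$. Hörmander's theorem gives smoothness. The formulas for $J$ follow from $\nu(L_Ne_x)=0$.

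Identity (3.1) is the usual entropy balance [1, 12]. To justify it, take $\theta\in C_c^\infty(\mathbb R)$ with values in $[0,1]$, and a primitive $\theta_1$ of $\theta$. Apply stationarity to $\theta_1(\log\rho)$ times a cutoff in the total energy. The contribution of $A$ vanishes. Removing the cutoff yields the left side of (3.1) with the weight $\theta(\log\rho)$ inserted. The right side is then
$$
\nu\big(\theta(\log\rho)(k_1/T_L+k_N/T_R)\big)-2\int\!\!\int_0^\rho\theta(\log s)\,ds\,dr\,dp .
$$
Let $\theta\uparrow1$. ∎

Integration by parts gives the basic inequality
$$
\Big|\sum_x\nu(X_xg_x)\Big|\le\mathcal I^{1/2}\Big(\sum_x\nu(g_x^2)\Big)^{1/2}.\tag{3.2}
$$
Applied to (2.1), it closes the estimates only for a small temperature difference. We improve on (2.1) by averaging over fast rotations, in the spirit of [10].

**Lemma 3.2.** *For every $\delta>0$ there are $F\in\mathcal D$, depending on $(p_0,p_1,r_1)$, and $g_{-1},g_0,g_1\in\mathcal S$, such that*
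$$
j^a_0=LF+\sum_{y=-1}^1X_yg_y,\qquad |g_y|\le\delta\,|(p_{-1},\dots,p_2)|+C_\delta .
$$

**Proof.** Write $\varrho^2=p_0^2+p_1^2$, and take
$$
F=a\,V(r_1),\qquad a=\frac{-p_0(p_1-p_0)}{(p_1-p_0)^2+\delta^2\varrho^2+R^2}.
$$
The function $a$ is even and is homogeneous of degree zero in $(p_0,p_1,R)$. In particular $|\nabla a|\le C_\delta/R$. We have
$$
j_0^a-AF=-p_0V'(r_1)\frac{\delta^2\varrho^2+R^2}{(p_1-p_0)^2+\delta^2\varrho^2+R^2}+O(C_\delta/R).
$$
This function is odd in $(p_0,p_1)$. The angular integral of its absolute value is at most $C(\delta\varrho+R)+C_\delta/R$, so Lemma 2.1 applies with this bound. Finally $SF=\sum_yX_y(X_yF)$, and $|X_yF|\le C_\delta|p|/R$. Choose $R$ large and rescale $\delta$. ∎

**Proposition 3.1.** *We have $\max_xT_x+N|J|+N\mathcal I\le C$. Moreover, for $x<y$,*
$$
|T_x-T_y|+\|\nu\circ C_{x,y}^{-1}-\nu\|_{TV}\le C\Big(\frac{y-x}N\Big)^{1/2}.\tag{3.3}
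$$

**Proof.** Summing (2.1) gives
$$
\gamma(T_x-T_y)=(y-x)J-\sum_{z=x}^{y-1}\nu(j^a_z).\tag{3.4}
$$
Put $B=\delta^2\max_x T_x+C_\delta^2+1$, and let $N\ge\delta^{-2}$. Use Lemma 3.2 for $2\le z\le N-2$, and (2.1) for the two remaining bonds. By (3.1) and (3.2), the sum in (3.4) is bounded by $C(N|J|B)^{1/2}$, with $C$ independent of $\delta$.

The choice $x=1$, $y=N$ gives $N|J|\le CB$. Then (3.4) gives $\max_x T_x\le CB$. A small $\delta$ proves the first assertion.

The bound on $T_x-T_y$ now follows from (3.4), (2.1) and (3.2). Applying (2.2) to $\sqrt\rho$ shows that $s_z$ changes $\nu$ by at most $C\mathcal I_z^{1/2}$ in total variation. Summing over $z$ completes the proof. ∎

## 4. The problem with $\epsilon=0$

We first identify the states that describe the chain at leading order. The argument follows [13].

**Proposition 4.1.** *(i) Consider a weak limit of the laws of $\tau_{x_N}\omega$ under $\nu_N$, where $x_N\to\infty$ and $N-x_N\to\infty$, or a weak limit of the average of these laws over all sites. It has the form $\int\mu_T\,m(dT)$, where $m$ is a probability on $(0,\infty)$ and $\int(T+|\log T|)\,dm<\infty$.*

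*(ii) If $f\in\mathcal B$ depends only on sites $x\ge2$, then $\nu_N(f)\to\hat f(T_L)$. The analogous statement holds at the right end.*

**Proof.** Let $\nu_\infty$ be the limit. By (3.2) it is invariant under all finite-dimensional rotations of the momenta. Schoenberg's theorem says that such a sequence is a scale mixture of independent Gaussians. Thus there is a random $T\ge0$ with $\mathbb ET<\infty$ such that, given $T$ and $r$, the $p_x$ are independent with law $\mathcal N(0,T)$.

By (3.1), $\nu_N(T_L\phi'(p_1)-p_1\phi(p_1))\to0$ for every test function $\phi$. Hence $p_1$ converges in law to $\mathcal N(0,T_L)$. Next apply Lemma 2.1 to $\log(\sigma+k_{x+1})-\log(\sigma+k_x)$. The resulting $g$ is bounded by $\int_0^{2\pi}|\log\tan^2\theta|\,d\theta$. By (3.2),
$$
\nu(\log(\sigma+k_x))\ge\nu(\log(\sigma+k_1))-C .
$$
Letting $N\to\infty$ and then $\sigma\to0$ gives $T>0$ and $\mathbb E|\log T|<\infty$.

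For $F\in\mathcal D$ not involving the end sites, $\nu_N(AF)=-\gamma\nu_N(SF)\to0$ by (3.2). Therefore $\nu_\infty(AF)=0$. Take $F=\phi(r)\sin p_x\prod_{i=1}^{j}\cos p_{x+i}$. By parity only $A_x$ contributes, so
$$
\mathbb E\Big[e^{-(j+1)T/2}\big(TD_x\phi+(V'(r_{x+1})-V'(r_x))\phi\big)\Big]=0\qquad(j\ge0).
$$
By the Weierstrass theorem, the inner bracket has zero mean conditionally on $T$.

Now condition on $T$, on $r_a+\dots+r_b$ and on the other $r$'s. The last identity says that $(r_a,\dots,r_b)$ has the law $\mu_T$ conditioned on its sum. Under $\mu_T$, the density on $\mathbb S$ of a long sum tends uniformly to a constant. Enlarging the interval proves (i).

For (ii) the same argument applies on the half-line, and the law of $p_1$ forces $T=T_L$. By (3.3), $T_x\to T_L$ for each fixed $x$. So $k_x$ is uniformly integrable, which covers $f\in\mathcal B$. ∎

We now turn to the inhomogeneous equation. Fix $T>0$. Until the end of this section, norms refer to $\mu_T$ and constants may depend on $T$. For a small $\alpha\in(0,1/4)$ let
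$$
\Lambda=[-n,n],\qquad I=[-n',n'],\qquad n'=\lfloor\alpha n\rfloor .
$$
The angles in $I$ will move, and the momenta in $\Lambda$ will act as an energy reservoir. Define
$$
W=\sum_{x=-n'}^{n'+1}V(r_x),\qquad s=\tfrac12\sum_{x\in\Lambda}p_x^2,\qquad E=s+W,\qquad a=n+\tfrac12,\qquad t=s/a .
$$
The operator $A_I=\sum_{x\in I}A_x$ conserves $y=(E,q_{-n'-1},q_{n'+1})$. Let $\Pi$ be the conditional expectation given $y$. Under $\Pi$, the angles $q_I$ have density proportional to $s^{a-1}=(E-W)^{a-1}$, and $p_\Lambda$ is uniform on its sphere. All functions below are invariant under a common rotation of the angles, so they are functions of $(r,p)$.

Let $\chi=\eta(E/n)$, where $\eta$ is smooth with values in $[0,1]$, vanishes on $(-\infty,T/3]$ and equals $1$ on $[T/2,\infty)$. We take $\alpha$ so small that $W\le nT/8$. Then, for $E\ge nT/4$, we have $E/2\le s\le E$, and $t$ is bounded below. We write $\nabla$ for the gradient in $q_I$ at fixed $y$.

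**Lemma 4.1.** *If $\alpha$ is small and $n$ is large, then $\Pi(\psi-\Pi\psi)^2\le C\,\Pi|\nabla\psi|^2$ for all smooth $\psi(q_I)$ and all $y$ with $E\ge nT/4$.*

**Proof.** We use path coupling [7]. Call *blocks* the intersections with $I$ of all intervals of $b$ sites that meet $I$. Resample each block from its conditional law at rate one. Start from two configurations that differ at a single site.

Each of the $b$ blocks containing that site removes the disagreement.

At most two other blocks are adjacent to the site. Up to $O(b^2/n)$ in total variation, their conditional laws are Markov bridges with kernel $e^{-\beta V(q'-q)}$, for a common $\beta\le C$. The transition densities of these bridges are bounded below. They can therefore be coupled with at most $C_0$ expected disagreements, where $C_0$ does not depend on $b$ or $\alpha$.

For every other block, the change only shifts $s$ by $O(1)$. The two conditional laws then differ by $O(b/n)$ in total variation.

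The drift of the Hamming distance is thus at most $-b+2C_0+Cb^3/n+C\alpha b^2$. This is at most $-1$ if we choose $b$, then $\alpha$, then $n$. A reversible dynamics that contracts the Lipschitz seminorm at rate one has spectral gap at least one [9]. Finally, each conditional law on a block satisfies a Poincaré inequality with a constant depending on $b$, since its density is bounded above and below. ∎

Let $\mathcal F_I$ be generated by the momenta in $I$ and the angle differences inside $I$. Let $\mathcal S_I$ consist of the $\mathcal F_I$-measurable elements of $\mathcal S$.

**Proposition 4.2.** *For $f\in\mathcal S_I$ there are $F,\tilde f\in\mathcal S$ such that*
$$
\chi(f-\Pi f)=A_IF+\tilde f,\qquad P_\Lambda\tilde f=0 .
$$
*For $x\notin I$ the function $A_xF$ is odd in $p_x$. Moreover, with $C$ independent of $n$,*
$$
\|\tilde f\|\le C\|f\|,\qquad \sum_{x\notin I}\|A_xF\|+\sum_x\|X_xF\|\le Cn\|f\| .
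$$

**Proof.** Write $P=P_\Lambda$. On functions of $(q_I,y)$, the compressed operator is
$$
\mathcal M=-PA_I^2=-t\Delta+\nabla W\cdot\nabla .
$$
It is elliptic on the torus $\mathbb S^I$, and $\Pi(\psi\mathcal M\psi)=\Pi(t|\nabla\psi|^2)$. The Hessian of $-a\log s$ is at least $\nabla^2W/t$. Bochner's identity for the weight $s^a$ therefore gives
$$
\Pi(t|\nabla^2\psi|^2)\le\Pi\big((\mathcal M\psi)^2/t\big)+4\|V''\|_\infty\Pi|\nabla\psi|^2 ,
$$
where $|\nabla^2\psi|$ is the Hilbert–Schmidt norm. Together with Lemma 4.1, this yields
$$
\Pi|t\nabla\psi|^2+\Pi|t\nabla^2\psi|^2\le C\,\Pi(\mathcal M\psi)^2 .\tag{4.1}
$$

Let $\phi$ solve $\mathcal M\phi=Pf-\Pi f$ with $\Pi\phi=0$. The operators $\mathcal M/t$ form a smooth elliptic family in $1/E$ and the end angles, and these parameters range in a compact set. So $\chi\phi\in\mathcal S$. Set
$$
F=-\chi\,p_I\cdot\nabla\phi,\qquad \tilde f=\chi(1-P)\big(f+p_I\cdot\nabla^2\phi\,p_I\big).
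$$
The stated identity follows by computing $A_IF$. For a symmetric matrix $M$, the variance of $p\cdot Mp$ on the sphere is at most $2t^2|M|^2$. Hence (4.1) gives $\|\tilde f\|\le C\|f\|$.

Let $\partial$ be the derivative in one coordinate of $y$. Differentiating the equation for $\phi$ gives
$$
\mathcal M\partial\phi=(1-\Pi)\big[\partial Pf+(\partial t)\Delta\phi-\nabla\partial W\cdot\nabla\phi\big].
$$
Here $|\partial t|\le C/n$, $|\Delta\phi|\le\sqrt n\,|\nabla^2\phi|$ and $|\nabla\partial W|\le C$. To bound the first term, let $s'$ be the kinetic energy in $\Lambda\setminus I$, and let $a'=n-n'$. On the sphere, $p_I$ has density proportional to $s^{1-a}(s-|p_I|^2/2)_+^{a'-1}$. Therefore
$$
\partial Pf=(\partial s)\,P\Big[f\Big(\frac{a'-1}{s'}-\frac{a-1}s\Big)\Big],\qquad |\partial Pf|\le C\,P(|f|\,n/s').
$$
The variable $n/s'$ is independent of $f$ and is bounded in $L^2$. So (4.1) gives $\|t\,\partial(\chi\nabla\phi)\|\le C\|f\|$.

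For $x\in\Lambda\setminus I$, the vector $A_xy$ is $p_x$ times a bounded function of the angles. Thus $A_xF$ is odd in $p_x$, and $\|A_xF\|\le C\|f\|$. For $x\notin\Lambda$ it vanishes. The same bound holds for $X_xF$ on the two bonds leaving $\Lambda$. On the inner bonds $X_x$ acts only on the factor $p_I$, and the bound follows from (4.1). There are $O(n)$ terms in all. ∎

## 5. The asymptotic expansion of the current

**Proposition 5.1.** *Let $m$ be a finite measure on $(0,\infty)$ with $\int T\,dm<\infty$. For every $\delta>0$ there are $F\in\mathcal D$, $h\in\mathcal B$ and $g\in\mathcal G$ such that*
$$
j^a_0=LF+h-\tau h+X_0g,\qquad \int\|g\|_T^2\,m(dT)\le\delta^2 .\tag{5.1}
$$

**Remark 5.1.** The identity holds for every configuration. The function $F$ is the first-order corrector, and $h$ is the hydrodynamic part. The same functions serve at all temperatures charged by $m$, which is why the temperature need not be expanded.

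We argue by duality. Put $\mu_m=\int\mu_T\,dm$. Let $\mathcal Z$ be the space of $g\in\mathcal G$ such that $X_0g=LF+h-\tau h$ for some $F\in\mathcal D$ and $h\in\mathcal B$. By (2.1), it is enough to prove that $\mathcal Z$ is dense in $L^2(\mu_m)$.

Let $w\perp\mathcal Z$, and put $w_x=\tau_xw$. Shifting a function of $\mathcal B$ changes it by a term of the form $h-\tau h$. Hence, for finite families $g_x\in\mathcal G$ and for $F\in\mathcal D$, $h\in\mathcal B$,
$$
\sum_xX_xg_x=LF+h-\tau h\quad\Longrightarrow\quad\sum_x\mu_m(w_xg_x)=0 .\tag{5.2}
$$
We need three lemmas to show that $w=0$.

**Lemma 5.1.** *For $m$-almost every $T$, the formula*
$$
\ell_T\Big(LF+\sum_xX_xg_x\Big)=-\sum_x\mu_T(w_xg_x),\qquad F,g_x\in\mathcal S,
$$
*defines a linear functional.*

**Proof.** Suppose $\sum X_xg_x=LF$. Take $\theta\in C_c^\infty(0,\infty)$, and set
$$
\theta_n=\theta\Big(\frac1{2n}\Big[\sum_{x=-n}^ne_x+V(r_{n+1})\Big]\Big).
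$$
Only the operators at the two ends of the interval act on $\theta_n$. By Lemma 2.1, $L\theta_n=\sum X_xb_x$ with four bonds near $\pm n$. Each $b_x$ is bounded by $Cn^{-1/2}$ times the norm of finitely many momenta outside $[-n,n]$. For large $n$,
$$
\sum X_x(\theta_ng_x)+\sum X_x(Fb_x)=L(\theta_nF),
$$
and (5.2) applies to this identity.

On the support of $\theta_n$, the momenta in $[-n,n]$ lie on spheres of radius $O(\sqrt n)$. There each momentum has bounded moments of every order. Hence $\|\theta_ng_x\|_T\le C$ and $\|Fb_x\|_T\le C\sqrt{T/n}$, uniformly in $T$. The law of large numbers and dominated convergence give
$$
\int\theta(\hat e(T))\sum_x\mu_T(w_xg_x)\,m(dT)=0 .
$$
Since $\theta$ is arbitrary, the sum vanishes for almost every $T$.

Finally, the admissible families $(g_x)$ with given range and given polynomial growth form a separable space for a weighted supremum norm. So one null set serves for all of them. ∎

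Fix such a $T$, and drop it from the notation when possible. Let $\Lambda$ be an interval. By Lemma 2.1, $\ell$ is $L^2$-bounded on $\{f\in\mathcal S:P_\Lambda f=0\}$. It is represented there by some $v_\Lambda\in L^2(\mu_T)$ with $P_\Lambda v_\Lambda=0$. In particular $X_xv_\Lambda=w_x$ weakly on the bonds of $\Lambda$.

**Lemma 5.2.** *For $m$-almost every $T$, $\|v_{[-n,n]}\|_T=o(n^{3/2})$.*

**Proof.** Write $v=v_\Lambda$. The increment $v\circ s_x-v$ is determined by $w_x$. It therefore equals $\tau_x\zeta$, where $\zeta$ is centred, does not depend on $\Lambda$, and satisfies $\|\zeta\|\le2\|w\|$. Put $Z_T(p_0)=\mu_T(\zeta\,|\,p_0)$. We claim that
$$
v\circ C_{x,y}-v=\sum_{z=x}^{y-1}(\tau_z\zeta)\circ C_{x,z}=(y-x)Z_T(p_x)+o(y-x)\quad\text{in }L^2(\mu_T).\tag{5.3}
$$
By approximation, it suffices to check the second equality for bounded local $\zeta$. In that case, given $p_x$, the summands have a finite range of dependence. Apart from the first few, they have mean $Z_T(p_x)$. This proves (5.3).

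We next show that $Z_T=0$. Take $G:\mathbb R\to\mathbb R^2$ bounded with all its derivatives, and a smooth $\theta$ on $\mathbb R^2$. Set
$$
h=\theta\Big(\frac1n\sum_{x=1}^nG(p_x)\Big),\qquad d=\tau h-h=h\circ Q-h,
$$
where $Q=C_{1,n}^{-1}\circ C_{1,n+1}$ exchanges $p_1$ and $p_{n+1}$. By Lemma 2.1 and (5.2), $\int\ell_T(d)\,dm=0$. Since $d\circ Q=-d$,
$$
\ell_T(d)=-\tfrac12\mu_T\big((v\circ Q-v)\,d\big).
$$
By (5.3),
$$
v\circ Q-v=(v\circ C_{1,n+1}-v)-(v\circ C_{1,n}-v)\circ Q=n\big(Z_T(p_1)-Z_T(p_{n+1})\big)+o(n).
$$
The function $nd$ is bounded. It differs from $\nabla\theta(\hat G(T))\cdot(G(p_{n+1})-G(p_1))$ by a term that tends to zero in probability. In particular $|\ell_T(d)|\le C\|w\|_T$, and dominated convergence gives
$$
\int\nabla\theta(\hat G(T))\cdot\mu_T(Z_TG)\,m(dT)=0 .
$$
Choose $G_1=\cos$, so that $\hat G_1=e^{-T/2}$ is injective. Functions $\theta$ of the first variable give $\mu_T(Z_TG_1)=0$ for almost every $T$. Functions $\theta(a_1,a_2)=a_2\theta_1(a_1)$ then give $\mu_T(Z_TG_2)=0$. A countable family of $G_2$ yields $Z_T=0$.

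By (5.3) and (2.2), uniformly in $x<y$ in $[-n,n]$,
$$
\|(1-P_{\{x,y\}})v\|\le\|v-v\circ C_{x,y-1}\|+\|w\|=o(n).
$$
The spectral gap of the Kac walk [8] states that
$$
\|v-P_\Lambda v\|^2\le\frac4{|\Lambda|-1}\sum_{x<y}\|(1-P_{\{x,y\}})v\|^2 .
$$
The right side is $o(n^3)$. ∎

We return to the notation of Section 4. Let $I'=[-b,b]$ with $b=n'-1$.

**Lemma 5.3.** *There is an $\mathcal F_I$-measurable $u$ with $\|u\|=o(n^{3/2})$ such that $X_xu=\mu(\chi w_x|\mathcal F_I)$ on the bonds of $I$, and*
$$
|\mu(u\,LF)|\le Ce^{-cn}\|F\|\qquad(F\in\mathcal S_{I'}).
$$

**Proof.** Take $f\in\mathcal S_I$, and let $F,\tilde f$ be as in Proposition 4.2. Write
$$
A_IF=LF-\sum_{x\notin I}A_xF-\gamma\sum_xX_x^2F .
$$
The functional $\ell$ vanishes on $LF$. On a function odd in one momentum, it is bounded by $C$ times the $L^2$ norm. Hence $|\ell(A_IF)|\le Cn\|f\|$, and
$$
|\ell(\chi(f-\Pi f))|\le C(n+\|v_\Lambda\|)\|f\| .
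$$
Define $u$ by $\mu(uf)=\ell(\chi(f-\Pi f))$. Lemma 5.2 bounds its norm, and the choice $f=X_xg$ identifies $X_xu$.

Now let $F\in\mathcal S_{I'}$. Then $LF\in\mathcal S_I$ and $\Pi LF=0$. Also $L(\chi F)=\chi LF+FL\chi$, so
$$
\mu(uLF)=-\ell(FL\chi)=-\sum_{x\in\Lambda\setminus I}\ell(FA_x\chi)-\gamma\sum_{x\in\{-n-1,\,n\}}\ell\big(X_x(FX_x\chi)\big).
$$
Each $FA_x\chi$ is odd in $p_x$. All terms are supported in $\{s'\le nT/2\}$. This event is independent of $F$ and has exponentially small probability. ∎

**Proof of Proposition 5.1.** Put $\bar u=\mu(u|\mathcal F_{I'})$. On the bonds of $I'$, put $z_x=X_x\bar u=\mu(\chi w_x|\mathcal F_{I'})$. Let $A'$ be the Liouville operator of $I'$ with free ends. For $F\in\mathcal S_{I'}$, Lemma 5.3 gives
$$
\Big|\mu(\bar uA'F)-\gamma\sum_x\mu(z_xX_xF)\Big|\le C(1+\|u\|)\big(\|\partial_{p_b}F\|+\|\partial_{p_{-b}}F\|\big)+Ce^{-cn}\|F\| .\tag{5.4}
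$$
We cannot take $F=\bar u$, because $\bar u$ lacks regularity. We use instead a cutoff that acts in space and in frequency together.

Let $\partial_i$ run over the derivatives in the variables of $\mathcal F_{I'}$, and let $x(i)$ be the corresponding site. For $R\in[b/4,b/2]$ define
$$
\mathcal N=\sum_ie^{|x(i)|-R}\partial_i^*\partial_i,\qquad \mathcal R=(1+\mathcal N)^{-1},\qquad\mathcal E(F)=\mu(F\mathcal NF).
$$
The operator $\mathcal N$ is a sum of one-variable operators, and its eigenfunctions lie in $\mathcal S_{I'}$. The operators $A'$ and $X_x$ are bounded from the domain of $\mathcal N$ to $L^2$. So (5.4) and the identities below extend to that domain. Since $\mathcal N$ is proportional to $e^{-R}$, the spectral theorem gives
$$
\int\mathcal E(\mathcal Rf)\,dR\le\|f\|^2 .\tag{5.5}
$$

For $Y=A'$ or $Y=X_x$, antisymmetry gives
$$
c_Y(F,G):=\mu(\mathcal NG\;YF+YG\;\mathcal NF)=\sum_ie^{|x(i)|-R}\mu\big(\partial_iG\,[\partial_i,Y]F+\partial_iF\,[\partial_i,Y]G\big).
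$$
Each commutator is a combination, with bounded coefficients, of derivatives at neighbouring sites. Hence
$$
|c_{A'}(F,G)|^2\le C\mathcal E(F)\mathcal E(G),\qquad \Big(\sum_x|c_{X_x}(F,G_x)|\Big)^2\le C\mathcal E(F)\sum_x\mathcal E(G_x).
$$

Now take $F=\mathcal R\bar u$. The right side of (5.4) is exponentially small, because $\|\partial_{p_{\pm b}}F\|^2\le e^{-b/2}\|u\|^2$. Let the superscripts $o$ and $e$ denote odd and even parts under $p\mapsto-p$. This reflection commutes with $\mathcal N$ and anticommutes with $A'$. Using $\bar u=F+\mathcal NF$, we find
$$
\mu(\bar uA'F)=\tfrac12c_{A'}(F,F)=c_{A'}(F^o,F^e),
$$
$$
\mu(z_xX_xF)=\mu(z_x\mathcal Rz_x)+c_{X_x}(F,\mathcal Rz_x).
$$
It follows that
$$
\gamma\sum_x\mu(z_x\mathcal Rz_x)\le C\,\mathcal E(\mathcal R\bar u)^{1/2}\Big(\mathcal E(\mathcal R\bar u^o)+\sum_x\mathcal E(\mathcal Rz_x)\Big)^{1/2}+o(1).\tag{5.6}
$$
Decomposing $\bar u$ by its parity in each momentum and using (2.2), we get $\|\bar u^o\|^2\le C\sum_x\|z_x\|^2\le Cn$. By (5.5), the average over $R$ of the right side of (5.6) is at most
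$$
Cb^{-1}\|u\|\sqrt n+o(1)=o(n).
$$

On the left side of (5.6), every term is nonnegative. Fix $\phi\in\mathcal S$. For $|x|\le b/8$, the variational formula for $\mathcal R$ gives
$$
\mu(z_x\mathcal Rz_x)\ge2\mu(z_x\tau_x\phi)-\|\phi\|^2-\mathcal E(\tau_x\phi)\longrightarrow2\mu(w\phi)-\|\phi\|^2,
$$
uniformly in $x$ and $R$. The number of these $x$ is proportional to $n$, so the limit must be nonpositive for every $\phi$. Hence $w=0$ in $L^2(\mu_T)$ for $m$-almost every $T$. ∎

## 6. The thermal conductivity

Consider the chain with variables $(r_x,p_x)$, $x\in\mathbb Z/N\mathbb Z$, without baths and in equilibrium under $\mu_T$. Put $\mathcal J=\sum_xj^a_x$, and
$$
\kappa_{N,\lambda}(T)=\gamma+\frac1{NT^2}\int_0^\infty e^{-\lambda t}\,\mathbb E_T[\mathcal J(t)\mathcal J(0)]\,dt .
$$
Its limit is the Green–Kubo conductivity (cf. [2, 3]).

**Proposition 6.1.** *The limit $\kappa(T)$ of $\kappa_{N,\lambda}(T)$ exists as $N\to\infty$ and $\lambda\to0$ jointly. It is continuous in $T$, and*
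$$
\gamma\le\kappa(T)\le\gamma+\|V''\|_\infty/\gamma .
$$
*The first inequality is strict unless $V$ is constant. For every identity of the form (5.1),*
$$
|\gamma+\hat h'(T)-\kappa(T)|\le C\|g\|_T/T,\tag{6.1}
$$
*where $C$ depends only on $V$ and $\gamma$.*

**Proof.** Apply $f\mapsto\sum_xx\operatorname{Cov}_T(f,e_x)$ to (5.1). The left side vanishes by parity. Using $L^*=-A+\gamma S$, we obtain
$$
T^2\hat h'(T)=-\sum_x\mu_T(Fj^a_x)+\mu_T(g\,p_0p_1).\tag{6.2}
$$

On the ring, the dynamics is a smooth flow on compact energy shells. So $C_c^\infty$ is a core for $L$, and on its domain
$$
-\mu_T(\psi L\psi)=\gamma\,\mathfrak D(\psi),\qquad \mathfrak D(\psi)=\sum_x\|X_x\psi\|_T^2 .
$$
By (2.1) and the identity $\mu_T(V'^2)=T\mu_T(V'')$,
$$
|\mu_T(\mathcal J\psi)|^2\le NT^2\|V''\|_\infty\,\mathfrak D(\psi).\tag{6.3}
$$
Let $\psi=(\lambda-L)^{-1}\mathcal J$. Then
$$
NT^2(\kappa_{N,\lambda}-\gamma)=\mu_T(\mathcal J\psi)=\lambda\|\psi\|_T^2+\gamma\mathfrak D(\psi).\tag{6.4}
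$$
With (6.3), this gives the two bounds on $\kappa_{N,\lambda}$.

Put $\Gamma_F=\sum_x(\tau_xF-\hat F)$, so that $\|\Gamma_F\|_T^2=O(N)$. By (5.1),
$$
(\lambda-L)(\psi+\Gamma_F)=\lambda\Gamma_F+\sum_xX_x\tau_xg .
$$
Testing with $\psi+\Gamma_F$ gives $\mathfrak D(\psi+\Gamma_F)\le N\|g\|_T^2/\gamma^2+O(\lambda N)$. By (6.2) and (6.3), every limit point of $\kappa_{N,\lambda}(T)$ satisfies (6.1). Proposition 5.1 with $m=\delta_T$ now shows that the limit exists. It also gives continuity, since $\hat h'$ and $\|g\|_T$ are continuous in $T$.

For strictness, put $s=(p_0^2+p_1^2)/2$ and $E=s+V(r_0)+V(r_1)+V(r_2)$. Let
$$
\phi=\theta(E)\,V'''(r_1)\,\frac{p_0+p_1}{s},
$$
where $\theta\ge0$ is a nonzero test function supported in $(3\max V,\infty)$. The function $(A_0+A_1)\phi$ has zero mean on circles in $(p_0,p_1)$. The functions $A_{-1}\phi$ and $A_2\phi$ are odd in $p_{-1}$ and $p_2$ respectively. So $L^*\phi$ is a finite sum of terms $X_xg_x$.

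If $\kappa(T)=\gamma$, then (6.4) gives $\mu_T(\mathcal J\Gamma_\phi)=\mu_T(\psi(\lambda-L^*)\Gamma_\phi)=o(N)$. Direct integration gives instead $\mu_T(\mathcal J\Gamma_\phi)=cN\int_{\mathbb S}V''^2$ with $c>0$. Hence $V$ is constant. ∎

Define $K(T)=\int_0^T\kappa$. It is Lipschitz and strictly increasing.

**Corollary 6.1.** *Let $m_0$ be a finite measure on $(0,\infty)$ with $\int(T+|\log T|)\,dm_0<\infty$. For every $\delta>0$ there is an identity of the form (5.1) with*
$$
\int\|g\|_T^2\,dm_0\le\delta^2,\qquad\int|\gamma T+\hat h(T)-K(T)|\,dm_0\le\delta .
$$

**Proof.** Let $M(T)=m_0((0,T])$ for $T<1$, and $M(T)=m_0([T,\infty))$ for $T\ge1$. The measure $m=m_0+M(T)\,dT/T$ is finite and has a first moment, so Proposition 5.1 applies to it. Add a constant to $h$ so that $\gamma+\hat h(1)=K(1)$. By (6.1) and Fubini's theorem, the second integral is at most $C\int\|g\|_T\,dm$, which can be made arbitrarily small. ∎

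## 7. Rigorous results: large energies

The functions $h$ and $g^2$ grow like the energy. To pass to the limit we therefore need uniform integrability of the $k_x$. We first record a consequence of stationarity.

Suppose that
$$
j^a_0=LF+h-\tau h+\sum_zX_zg_z,
$$
with $F\in\mathcal D$, $h\in\mathcal B$ and finitely many $g_z\in\mathcal S$ of linear growth. Call $G$ *admissible* if it is the square of a function in $C_c^\infty(0,1)$. Let $\nabla_NG$ and $\Delta_NG$ be its first and second difference quotients on the grid $x/N$. For admissible $G_1,\dots,G_j$ set
$$
\Phi_i=\frac1N\sum_xG_i(x/N)e_x-\frac1{N^2}\sum_x\nabla_NG_i(x)\tau_xF,\qquad \tilde g_{i,y}=\sum_z\nabla_NG_i(y-z)\,\tau_{y-z}g_z .
$$

**Lemma 7.1.** *Let $\Psi$ be smooth on $\mathbb R^j$, with bounded first and second derivatives, evaluated at $\Phi=(\Phi_i)$. Then*
$$
\begin{aligned}
\Big|\sum_i\nu\Big(\partial_i\Psi\,\frac1N\sum_x\Delta_NG_i(x)(\gamma k_x+\tau_xh)\Big)\Big|
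&\le C\sum_i\nu\Big((\partial_i\Psi)^2\frac1N\sum_y\tilde g_{i,y}^2\Big)^{1/2}\\
&\quad+C'\nu\Big(|\nabla^2\Psi|(1+|\Phi|)\frac{\max_xk_x}N\Big)+O(1/N).
\end{aligned}
$$
*Here $C$ depends only on the model, while $C'$ may also depend on $F$ and the $G_i$.*

**Proof.** For large $N$, summation by parts gives
$$
N^2L_N\Phi_i=\frac1N\sum_x\Delta_NG_i(x)(\gamma k_x+\tau_xh)+\sum_yX_y\tilde g_{i,y}.
$$
Since $\sqrt{G_i}$ is Lipschitz, $|\nabla_NG_i(y)|^2\le C'\big(G_i(\frac yN)+G_i(\frac{y+1}N)\big)$. Therefore
$$
N^2\sum_y(X_y\Phi_i)^2\le \frac{C'}{N^2}\sum_y\big(|\nabla_NG_i(y)|^2k_yk_{y+1}+k_y\big)\le C'(1+|\Phi_i|)\frac{\max_xk_x}N .
$$
This bounds the second-order term in the identity $N^2\nu(L_N\Psi(\Phi))=0$.

In the terms containing $X_y\tilde g_{i,y}$, move $\partial_i\Psi$ inside $X_y$, and use (3.2) with $N\mathcal I\le C$. The resulting commutator is bounded by a multiple of
$$
|\nabla^2\Psi|\sum_{i,y}\big(N^2(X_y\Phi_i)^2+N^{-2}\tilde g_{i,y}^2\big).
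$$
The first part was estimated above, and the second has expectation $O(1/N)$. ∎

**Proposition 7.1.** *We have*
$$
\lim_{B\to\infty}\limsup_{N\to\infty}\frac1N\sum_x\nu_N\big((k_x-B)_+\big)=0 .
$$
*In particular, $\nu_N(\max_xk_x)/N\to0$.*

**Proof.** *Step 1: bounded total energy.* Put $R_x=\sum_{y\le x}(k_y-\bar k)$, and
$$
g_x=p_xp_{x+1}\Big(R_x-\frac{k_x-k_{x+1}}3\Big),\qquad1\le x<N.
$$
We have $X_x(p_xp_{x+1})=k_{x+1}-k_x$ and $X_xR_x=2p_xp_{x+1}$. Moreover,
$$
X_x\big(p_xp_{x+1}(k_x-k_{x+1})\big)=6k_xk_{x+1}-k_x^2-k_{x+1}^2 .
$$
The mixed terms cancel, and summation by parts gives
$$
\sum_xX_xg_x\le-\frac13\sum_xk_x^2+N\bar k^2,\qquad\sum_xg_x^2\le C(N\bar k)^2\sum_xk_x^2 .
$$
The event $\{\bar k\le M\}$ is invariant under rotations, so we may insert its indicator in (3.2). Since $N\mathcal I\le C$, we obtain
$$
\nu\Big(\mathbf 1_{\{\bar k\le M\}}\frac1N\sum_xk_x^2\Big)\le CM^2 .
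$$
It remains to show that $\bar k$ is uniformly integrable.

*Step 2: the boundary layers.* Call *layers* the sites within distance $2\eta N$ of the two ends. Write $(k_x-B)_+=k_x-\min(k_x,B)$. In the left layer, (3.3) gives
$$
\nu((k_x-B)_+)\le\nu((k_1-B)_+)+C(1+B)\sqrt\eta ,
$$
and the right layer is similar. The variables $k_1$ and $k_N$ are uniformly integrable, since they converge in law together with their means. Thus, given $\delta>0$, we can choose $B$ and then $\eta\le\delta$ so that $\nu((k_x-B)_+)\le\delta$ in both layers, for all large $N$.

*Step 3: the bulk.* Choose an admissible $G$ equal to $\xi(1-\xi)$ on $[\eta,1-\eta]$, with $|G'|\le C$ and $|G''|\le C/\eta$. Choose a convex $\Psi$ with
$$
\Psi'=0\ \text{on }(-\infty,M],\qquad\Psi'=1\ \text{on }[M^2,\infty),\qquad\Psi''(z)\le\frac C{z\log M}\ \text{ for }z>0 .
$$
Apply Lemma 7.1 to the identity of Lemma 3.2, for which $h=0$. Note that $\nu(\Phi>M)\le C/M$ for large $N$, and that $\max_xk_x\le N\bar k$.

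Let $\bar k_\eta$ be the contribution to $\bar k$ from outside the layers, where $\Delta_NG=-2$. We obtain
$$
2\gamma\,\nu(\Psi'\bar k_\eta)\le C\max_{\text{layers}}\nu(\Psi'k_x)+C\Big(\delta^2+\frac{C_\delta^2}M\Big)^{1/2}+\frac{C_{\delta,\eta}}{\log M}+O(1/N).
$$
By Step 2, the maximum is at most $\delta+CB/M$. Hence $\limsup_N\nu(\bar k_\eta\mathbf 1_{\{\Phi\ge M^2\}})\le C\delta$ for large $M$.

On $\{\Phi<M^2\}$ we have $\bar k_\eta\le CM^2/\eta$. Finally, $\nu(\bar k-\bar k_\eta)\le C\eta$. So $\bar k$ is within $C\delta$ of a bounded variable in $L^1$, and $\delta$ is arbitrary. ∎

## 8. Well-posedness of the limit equation

The problem $(\kappa(T)T')'=0$, with $T(0)=T_L$ and $T(1)=T_R$, has the unique solution $T_*$ given by
$$
K(T_*(\xi))=(1-\xi)K(T_L)+\xi K(T_R).\tag{8.1}
$$
The limit of the steady states is a priori a random profile, so we need a stronger uniqueness statement. Brackets denote integration over $(0,1)$.

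**Proposition 8.1.** *Let $\Theta$ be a positive random function on $(0,1)$ with $\mathbb E\int\Theta<\infty$. Assume that*
$$
\lim_{\eta\to0}\frac1\eta\,\mathbb E\int_0^\eta\big(|\Theta(\xi)-T_L|+|\Theta(1-\xi)-T_R|\big)\,d\xi=0.\tag{8.2}
$$
*Assume also that, for all admissible $G_1,\dots,G_j$ and all $\Psi\in C_c^\infty(\mathbb R^j)$,*
$$
\mathbb E\sum_i\partial_i\Psi\big(\langle\hat e(\Theta),G_1\rangle,\dots,\langle\hat e(\Theta),G_j\rangle\big)\,\langle K(\Theta),G_i''\rangle=0 .\tag{8.3}
$$
*Then, almost surely, $\Theta=T_*$ almost everywhere.*

**Proof.** Put $d=\hat e(\Theta)-\hat e(T_*)$ and $c=K(\Theta)-K(T_*)$. Since $K(T_*)$ is affine, we may replace $K(\Theta)$ by $c$ in (8.3).

By truncation, (8.3) extends to smooth $\Psi$ with bounded gradient. It then extends to all $G_i\in C_c^\infty(0,1)$, because these are differences of admissible functions. A cutoff at distance $\eta$ from the ends, together with (8.2), extends it to $G_i=\sqrt2\sin(i\pi\xi)$.

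Let $\lambda_i=(i\pi)^2$, and take $\Psi=(1+Q)^{1/2}$ with
$$
Q=\sum_{i\le j}\lambda_i^{-1}e^{-\sigma\lambda_i}\langle d,G_i\rangle^2 .
$$
Letting $j\to\infty$ by dominated convergence gives
$$
\mathbb E\big[(1+Q_\sigma)^{-1/2}\langle e^{\sigma\Delta}d,c\rangle\big]=0 ,
$$
where $Q_\sigma$ is the full series and $e^{\sigma\Delta}$ is the Dirichlet heat semigroup.

Both $e^{\sigma\Delta}d$ and $c$ are bounded below by a constant. Their product is therefore at least $-C(|e^{\sigma\Delta}d|+|c|)$, and this lower bound converges in $L^1$ as $\sigma\to0$. Moreover $Q_\sigma\uparrow Q_0<\infty$, because $d\in L^1(0,1)$. Fatou's lemma gives
$$
\mathbb E\big[(1+Q_0)^{-1/2}\langle d,c\rangle\big]\le0 .
$$
Since $\hat e$ and $K$ are strictly increasing, $dc>0$ wherever $\Theta\ne T_*$. ∎

## 9. Estimate of the error

We can now prove the main result.

**Theorem 9.1.** *Let $V\in C^\infty(\mathbb S)$ and $\gamma,T_L,T_R>0$. Let $\nu_N$ be stationary laws of the chain, $\kappa$ the Green–Kubo conductivity, and $T_*$ the profile (8.1). Then:*

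*(i) $\displaystyle\lim_{N\to\infty}NJ_N=\int_{T_R}^{T_L}\kappa(T)\,dT=-\kappa(T_*(\xi))\,T_*'(\xi)$ for every $\xi\in(0,1)$.*

*(ii) $\displaystyle\lim_{N\to\infty}\max_{1\le x\le N}|\nu_N(p_x^2)-T_*(x/N)|=0$.*

*(iii) If $x_N/N\to\xi\in(0,1)$, the law of $\tau_{x_N}\omega$ under $\nu_N$ converges weakly to $\mu_{T_*(\xi)}$.*

It suffices to work along a subsequence of an arbitrary subsequence. By Proposition 3.1, we may assume that the random measures
$$
Y_N=\frac1N\sum_x\delta_{(x/N,\,\tau_x\omega)}
$$
converge in law to some $Y=d\xi\,Y_\xi(d\omega)$. By Proposition 7.1, the convergence extends to the integrals of $G(\xi)f(\omega)$, with $G$ continuous and $f\in\mathcal B$, and these integrals are uniformly integrable. By Proposition 4.1,
$$
\mathbb E\int Y_\xi\,d\xi=\int\mu_T\,\bar m(dT),\qquad\int(T+|\log T|)\,d\bar m<\infty .
$$

**Lemma 9.1.** *We have $Y_\xi=\mu_{\Theta(\xi)}$ for a random function $\Theta$ that satisfies (8.2).*

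**Proof.** Almost every $Y_\xi$ is shift-invariant. It is carried by configurations that are generic for some $\mu_T$, since its mean is. The ergodic theorem gives $Y_\xi=\int\mu_T\,m_\xi(dT)$.

We use a two-block comparison, as in [17]. By (3.3), for $1\le y-x\le\sigma N$,
$$
|\nu(\cos p_x\cos p_{x+1})-\nu(\cos p_x\cos p_y)|\le C\sqrt\sigma .
$$
Average over $x$ and $y$, let $N\to\infty$, and then let $\sigma\to0$. We obtain
$$
\mathbb E\int\Big[\int e^{-T}dm_\xi-\Big(\int e^{-T/2}dm_\xi\Big)^2\Big]d\xi=0 .
$$
So $m_\xi$ is a point mass $\delta_{\Theta(\xi)}$.

Next, use (3.3) to move a pair of adjacent momenta to the left end. Proposition 4.1(ii) gives
$$
\frac1\eta\,\mathbb E\int_0^\eta\big(e^{-\Theta/2}-e^{-T_L/2}\big)^2d\xi\le C\sqrt\eta,\qquad\frac1\eta\,\mathbb E\int_0^\eta\Theta\,d\xi\le T_L+C\sqrt\eta .
$$
Convergence in probability and this bound on the means imply convergence in $L^1$. The right end is treated in the same way. ∎

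**Proof of Theorem 9.1.** Fix $\delta>0$. Take $F,h,g$ from Corollary 6.1, with $m_0=\bar m+\delta_{T_L}+\delta_{T_R}$. Since $g^2\in\mathcal B$,
$$
\lim_{N\to\infty}\frac1N\sum_x\nu_N(\tau_xg^2)=\int\|g\|_T^2\,d\bar m\le\delta^2 .\tag{9.1}
$$

*The current.* Put $H=\gamma p_0^2+h$. Fix an integer $b$ large compared with the ranges of $F$, $h$ and $g$. For $b\le x<N-b$, stationarity and (5.1) give
$$
J_N=\nu(\tau_xH)-\nu(\tau_{x+1}H)+\nu(X_x\tau_xg).
$$
Sum over $x$. By Proposition 4.1(ii), the telescoping part converges to $\hat H(T_L)-\hat H(T_R)$. This is within $\delta$ of $K(T_L)-K(T_R)$. By (3.2) and (9.1), the last term contributes at most $C\delta$. Hence
$$
\limsup_{N\to\infty}\big|NJ_N-K(T_L)+K(T_R)\big|\le C\delta .
$$
Since $\delta$ is arbitrary, this proves (i).

*The profile.* Apply Lemma 7.1 with $\Psi\in C_c^\infty$. The second error term tends to zero by Proposition 7.1. By (9.1), the first is at most $C\delta$ in the limit, with $C$ depending only on $\Psi$, the $G_i$ and the model. Replacing $\hat H(\Theta)$ by $K(\Theta)$ costs another $C\delta$. Letting $\delta\to0$ gives (8.3), and Proposition 8.1 yields $\Theta=T_*$.

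Consider now the three functions of $x/N$
$$
\nu_N(p_x^2),\qquad\nu_N(\cos p_x),\qquad\nu_N(\cos p_x\cos p_{x+1}).
$$
They converge weakly to $T_*$, $e^{-T_*/2}$ and $e^{-T_*}$ respectively. They are equicontinuous by (3.3), so the convergence is uniform. The first limit is (ii).

Finally, by Proposition 4.1(i), every limit point in (iii) is a mixture of Gibbs measures. The other two limits show that $e^{-T/2}$ has mean $e^{-T_*(\xi)/2}$ and variance zero under the mixing measure. This proves (iii). ∎
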